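# Contractive Hardy–Littlewood inequalities on bounded symmetric domains of any rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every irreducible bounded symmetric domain, we prove that the critical embedding of the Hardy space $H^p$ into a weighted Bergman space is contractive, for all $p>0$ and all admissible weights. The extremal functions are the powers of reproducing kernels. We deduce this from a majorization theorem, which also covers a range of Hardy–Sobolev spaces. We further prove the sharp Wehrl $L^2$–$L^q$ inequality for all scalar holomorphic discrete series, on a half-line of real exponents containing $[3,\infty)$. No isoperimetric inequality is used.

## 1. Introduction

### Setting

Let $D\subset\mathbb C^n$ be an irreducible bounded symmetric domain in its circled realization. Let $r$ be its rank and $a,b$ its characteristic multiplicities, with $a=0$ when $r=1$. The dimension $n$ and the genus $\gamma$ satisfy
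$$n/r=1+b+(r-1)a/2,\qquad \gamma=2+b+(r-1)a .$$
The Bergman kernel is a multiple of $h(z,w)^{-\gamma}$, where the polynomial $h$ is the Jordan triple determinant. Put $h(z)=h(z,z)$. The invariant measure is $d\mu=h^{-\gamma}dV$, with $dV$ Lebesgue measure.

For the unit ball $\mathbb B_n$ we have $r=1$, $\gamma=n+1$ and $h(z,w)=1-\langle z,w\rangle$. For the ball of $N\times N$ matrices we have $r=N$, $\gamma=2N$ and $h(z,w)=\det(I-zw^*)$.

A *space with parameters $(p,\alpha)$* is one of the following spaces $X$ of holomorphic functions. In each, $\|1\|_X=1$.

* The Bergman space $A^p_\alpha\subset L^p(v_\alpha)$, for $p>0$ and $\alpha>\gamma-1$. Here $dv_\alpha=c_\alpha h^\alpha d\mu$ is a probability measure. For $\alpha\le\gamma-1$ the measure $h^\alpha d\mu$ is infinite.
* The Hardy space $H^p$, for $p>0$ and $\alpha=n/r$. Here $\|f\|^p=\sup_{t<1}\int_S|f(t\zeta)|^pd\sigma(\zeta)$, where $\sigma$ is the rotation invariant probability measure on the Shilov boundary $S$.
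* The Hilbert space $\mathcal H_\alpha$ with reproducing kernel $h(z,w)^{-\alpha}$, for $p=2$ and $\alpha>(r-1)a/2$. It equals $A^2_\alpha$ if $\alpha>\gamma-1$, and $H^2$ if $\alpha=n/r$.

We study the inequality
$$\|f\|_{A^q_\beta}\le\|f\|_X,\qquad q=p\beta/\alpha,\quad \beta>\max(\alpha,\gamma-1). \tag{1}$$
We say that (1) holds *with kernel extremals* if equality occurs exactly for the functions $f=c\,h(\cdot,w)^{-2\alpha/p}$, with $c\in\mathbb C$ and $w\in D$.

### Previous results

**The disc.** Dan, Guo and Wang [DGW] proved $\|F\|_{A^{2\beta}_\beta}\le\|F\|_{A^{2\alpha}_\alpha}$ for $1\le\alpha\le\beta$, where $A^2_1=H^2$. They assumed that $F$ is zero-free and that $F^\beta$ is a combination of two reproducing kernels. Kulikov [Ku] proved (1) for all functions and all $\alpha\ge1$, using the hyperbolic isoperimetric inequality. Llinares [Ll] and Brevig, Kulikov, Seip and Zlotnikov [BKSZ] extended it to $0<\alpha<1$.

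**The ball.** Li and Su, and Singh, adapted Kulikov's method to Hardy and Bergman spaces on $\mathbb B_n$, assuming the isoperimetric conjecture for complex hyperbolic space. Kalaj's recent preprint [Ka] proves that conjecture and derives the unconditional inequalities.

**Rank at least two.** The sharp results that I know of take $p=2$ and require $q/p$ to be an integer, so that tensor powers can be used. For holomorphic discrete series they are due to G. Zhang in the scalar case, and to van Haastrecht and Zhang in general; see [HZ]. Békollé, Sehba and Tchoundja [BST] proved non-sharp Hardy–Bergman embeddings on tube domains. They treat even $p$ with $q\ge2p$, and smaller $q$ for four Lorentz cones.

### New results

**Theorem A.** *Let $D$ have any rank, and let $X$ be one of the following:*

1. *$H^p$, with $0<p<\infty$;*
2. *$\mathcal H_\alpha$, with $\alpha>0$ and $ra/2\le\alpha\le n/r$.*

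*Then (1) holds with kernel extremals for every $\beta>\gamma-1$.*

The range of exponents is complete. Testing on kernels shows that $X\not\subset A^q_\beta$ if $q>p\beta/\alpha$, and smaller $q$ follow from Hölder's inequality. Thus **every inclusion $H^p(D)\subset A^q_\beta(D)$ is contractive**. For example, Carleman's inequality holds on the $N\times N$ matrix ball:
$$\frac1{V(D)}\int_D|f|^2\,dV\le\Big(\int_{U(N)}|f|\,d\sigma\Big)^2 .$$

Case 2 gives something new in rank one as well. Letting $\beta\downarrow n$ for polynomials, and then using density, we get
$$\|f\|_{H^{2n/\alpha}(\mathbb B_n)}\le\|f\|_{\mathcal H_\alpha(\mathbb B_n)},\qquad 0<\alpha\le n .$$
This extends Llinares' theorem from $n=1$ to every dimension.

The inequality in Theorem A is the case $\Phi(t)=e^{\beta t}$ of a stronger statement. For $f\in X$ put
$$u_f=|f|^{p/\alpha}h .$$

**Theorem B.** *Let $X$ be as in Theorem A. Let $\Phi:[-\infty,0]\to[0,\infty)$ be continuous and convex, with $\Phi(-\infty)=0$. If $\|f\|_X\le1$, then*
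$$\int_D\Phi(\log u_f)\,d\mu\le\int_D\Phi(\log h)\,d\mu .$$

The third result is the Wehrl inequality for real exponents.

**Theorem C.** *Let $D$ have any rank, and let $X=A^2_\alpha$ with $\alpha>\gamma-1$. Then (1) holds with kernel extremals whenever*
$$q\ge2+\frac{\gamma-1}{\alpha},\qquad\text{equivalently}\qquad\beta\ge\alpha+\frac{\gamma-1}2 .$$
*In particular, it holds for every real $q\ge3$.*

Taking $f=F^\alpha$ gives the inequality of [DGW], in this range, for every zero-free $F$ on every $D$.

Section 5 shows that in rank one the method gives (1) for all Bergman parameters. That case is known. It is included so that the paper contains the main theorem of [DGW] in full.

For $r\ge2$, I do not settle the range $\alpha<\beta<\alpha+(\gamma-1)/2$ left by Theorem C, nor the case $X=A^p_\alpha$ with general $p$.

### Method

We centre an extremal function and sum its second variations over the coordinate functions. This idea goes back to Hersch, and Frank and Lieb [FL] used it for sharp Sobolev inequalities. Obtaining the centring from a subcritical perturbation is an idea of Hang and Yang [HY].

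Theorem B combines these ideas with a truncation, which removes the need to know beforehand that the embedding is bounded. Theorem C also uses variations by adjoint shifts, together with an $L^1$ Hardy inequality for vector fields.

## 2. Preliminaries

### Standard facts

For the facts in this subsection see [Lo], [FK] and [Ko].

Let $K$ be the connected group of linear automorphisms of $D$. Let $e_1,\dots,e_r$ be a Jordan frame, with the $K$-invariant inner product normalized by $|e_j|=1$. Each $z\in D$ has the form $k\sum t_je_j$, with $k\in K$ and $0\le t_j<1$. Write $x_j=t_j^2$, $y_j=1-x_j$ and $y_0=1$. Then
$$|z|^2=\sum x_j,\qquad h(z)=\prod y_j,\qquad |\zeta|^2=r\quad(\zeta\in S).$$

The polynomial $h(z,w)$ has degree $r$ in $z$ and has no zeros on $\overline D\times D$. It satisfies $h(cz,w)=h(z,\bar cw)$ and $h(z,w)=1-\langle z,w\rangle+O(|w|^2)$.

There is an orthogonal Peirce decomposition $\mathbb C^n=\bigoplus_{0\le i\le j\le r}Z_{ij}$. Here $Z_{00}=0$, $Z_{jj}=\mathbb Ce_j$, $\dim Z_{0j}=b$, and $\dim Z_{ij}=a$ for $1\le i<j$.

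The function $\phi=-\log h$ is an exhaustion of $D$. It is a potential for the invariant Kähler metric $\langle B(z)^{-1}v,v\rangle$, where $B(z)$ is the Bergman operator. At $z=\sum t_je_j$, this operator acts on $Z_{ij}$ as the scalar $y_iy_j$. For real functions put
$$\Delta u=\sum g^{i\bar j}\partial_i\bar\partial_ju,\qquad \langle\nabla u,\nabla v\rangle=\operatorname{Re}\sum g^{i\bar j}\partial_iu\,\bar\partial_jv,$$
where $(g^{i\bar j})$ is the inverse metric. Green's formula reads $\int v\Delta u\,d\mu=-\int\langle\nabla v,\nabla u\rangle d\mu$ for compactly supported $v$. The description of $B$ gives
$$\Delta\phi=n,\qquad|\nabla\phi|^2=|z|^2\le r. \tag{2}$$

Let $\iota_w$ be the geodesic symmetry exchanging $0$ and $w$. The quantity $\phi(\iota_wz)$ is unchanged when the same automorphism is applied to $z$ and $w$. Moreover
$$\phi(\iota_wz)-\phi(z)=\phi(w)+\log|h(z,w)|^2=-2\operatorname{Re}\langle z,w\rangle+O(|w|^2), \tag{3}$$
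uniformly in $z$ as $w\to0$.

The operator
$$T_wf=(f\circ\iota_w)\,\big(h(w)/h(\cdot,w)^2\big)^{\alpha/p}$$
is an isometric involution of each space with parameters $(p,\alpha)$, and $u_{T_wf}=u_f\circ\iota_w$. For $H^p$ this holds because the Jacobian of $\iota_w$ on $S$ is $(h(w)/|h(\zeta,w)|^2)^{n/r}$.

Since $|f(0)|\le\|f\|_X$, it follows that $u_f\le1$ on the unit ball of $X$. By Montel's theorem and lower semicontinuity of the norm, this ball is compact for locally uniform convergence.

Fix a smooth $\chi:\mathbb R\to[0,1]$ with $\chi=0$ on $(-\infty,1]$, $\chi=1$ on $[2,\infty)$ and $|\chi'|\le2$. For $L\ge1$ put $\chi_L=\chi(\phi/L)$ and $\kappa_L=1-\chi_L$. Then $\kappa_L$ has compact support.

### The coordinate shifts

The space $\mathcal H_\alpha$ is the orthogonal sum of the $K$-irreducible polynomial spaces $\mathcal P_m$, indexed by integers $m_1\ge\dots\ge m_r\ge0$. The operators $M_j$ of multiplication by $z_j$ are bounded. Put
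$$\theta=a/2,\qquad l_j=m_j-(j-1)\theta,\qquad d_j^\pm=\prod_{k\ne j}\frac{l_j-l_k\pm\theta}{l_j-l_k}.$$
On $\mathcal P_m$, the operators $\sum M_j^*M_j$ and $\sum M_jM_j^*$ are respectively the scalars
$$S^+(m)=\sum_{j=1}^r d_j^+\,\frac{l_j+n/r}{l_j+\alpha},\qquad S^-(m)=\sum_{j=1}^r d_j^-\,\frac{l_j+(r-1)\theta}{l_j+\alpha-1}.$$
The first formula was conjectured in [GKP] and proved by Upmeier [Up]. The second is [AZ, Proposition 4.4], and we use it only for $\alpha>n/r$.

**Lemma 1.** *Let $f\in\mathcal H_\alpha$ have norm one.*

*(a) If $\alpha>0$ and $r\theta\le\alpha\le n/r$, then $\sum\|M_jf\|^2\le n/\alpha$.*

*(b) If $\alpha>n/r$ and $f$ is not constant, then $\sum\|M_jf\|^2-\sum\|M_j^*f\|^2<n/\alpha$.*

*Proof.* We have $S^+(0)=n/\alpha$ and $S^-(0)=0$. Put
$$\xi_j=l_j+\alpha,\qquad G^+=\sum \frac{d_j^+}{\xi_j},\qquad G^-=\sum \frac{d_j^-}{\xi_j-1}.$$
For $r\ge2$, partial fractions in $\alpha$ give
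$$1-\theta G^+=\prod_k\Big(1-\frac\theta{\xi_k}\Big),\qquad 1+\theta G^-=\prod_k\Big(1+\frac\theta{\xi_k-1}\Big).$$
Letting $\alpha\to\infty$ shows that $\sum d_j^\pm=r$. Regard the $m_j\ge0$ as real variables. Then
$$S^+=r-(\alpha-n/r)G^+,\qquad S^-=r-(\alpha-n/r+b)G^-,$$
$$-\frac{\partial G^+}{\partial m_j}=\frac1{\xi_j^2}\prod_{k\ne j}\Big(1-\frac\theta{\xi_k}\Big),\qquad -\frac{\partial G^-}{\partial m_j}=\frac1{(\xi_j-1)^2}\prod_{k\ne j}\Big(1+\frac\theta{\xi_k-1}\Big).$$
These four identities also hold for $r=1$.

In case (a), every $\xi_k$ is positive and at least $\theta$. So $S^+$ is nonincreasing in each $m_j$.

In case (b), every $\xi_k>1$. So $-\partial G^-/\partial m_j>|\partial G^+/\partial m_j|$, and $S^+-S^-$ is strictly decreasing in each $m_j$.

Decomposing $f$ into its $\mathcal P_m$-components proves both claims. ∎

### Centring and second variation

Let $q=p\beta/\alpha$. For nonzero $f\in A^q_\beta$, let $\rho_f$ be the probability measure proportional to $|f|^qdv_\beta$, or equivalently to $u_f^\beta d\mu$. Call $f$ *centred* if $\int z\,d\rho_f=0$.

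**Lemma 2.** *Some $T_wf$ is centred.*

*Proof.* Consider the continuous function
$$E_f(w)=\int\big(\phi(\iota_wz)-\phi(z)\big)d\rho_f(z)=\phi(w)+\int\log|h(z,w)|^2d\rho_f(z).$$
Let $t$ be the largest singular value of $w$. The polynomial $c\mapsto h(cz,w)$ has degree at most $r$, equals $1$ at $0$, and has no zeros in $|c|<1/t$. Hence
$$|h(z,w)|\ge(1-t)^r\ge(h(w)/2)^r.$$
Choose a compact set of $\rho_f$-measure at least $1-1/(4r)$. For $z$ in this set, $|h(z,w)|$ is bounded below uniformly in $w$. Therefore $E_f\ge\phi/2-C$, and $E_f$ has a minimum at some $w_0$.

By invariance, $E_{T_{w_0}f}(w)=E_f(\iota_{w_0}w)-E_f(w_0)$, which is minimal at $w=0$. By (3), $T_{w_0}f$ is centred. ∎

Call $f$ an *extremal* if $\|f\|_X=1$ and $f$ attains the norm of a bounded inclusion $X\subset A^q_\beta$. The same operator $T_w$ is an isometry of both spaces. Lemma 2 therefore gives the following principle.

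> (∗) If an extremal exists and every centred extremal is constant, then (1) holds with kernel extremals.

**Lemma 3.** *Let $f\in A^q_\beta$ be nonzero, and put $\psi=(q/\beta)\log|f|$. Then*
$$\beta\int|\nabla\psi|^2d\rho_f\le\beta\int|z|^2d\rho_f-n .$$

*Proof.* The function $U=|f|^q$ is plurisubharmonic. So $\Delta U$ is a positive measure, with density $\beta^2|\nabla\psi|^2U$ off the zero set of $f$. By (2),
$$\Delta(\kappa_Lh^\beta)=\big(\kappa_L(\beta^2|z|^2-\beta n)+O(1/L)\big)h^\beta .$$
Test $\Delta U$ against $\kappa_Lh^\beta$, let $L\to\infty$, and apply Fatou's lemma. ∎

For $\|f\|_X=1$ define
$$Q(f)=\begin{cases}n,&X=H^p,\\ \alpha\int|z|^2|f|^pdv_\alpha,&X=A^p_\alpha,\\ \alpha\sum\|M_jf\|^2,&X=\mathcal H_\alpha .\end{cases}$$
By Lemma 1(a), $Q(f)\le n$ for the spaces in Theorem A.

**Lemma 4.** *Assume either that $\varepsilon>0$ and $\Phi\in C^2(\mathbb R)$ vanishes near $-\infty$, or that $\varepsilon=0$ and $\Phi(t)=e^{\beta t}$. Suppose that*
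$$J_\varepsilon(f)=\int\Phi(\log u_f-\varepsilon\phi)\,d\mu$$
*attains a finite maximum over the unit sphere of $X$ at $f$. Put $\lambda=\log u_f-\varepsilon\phi$. If $\int\Phi'(\lambda)d\mu>0$ and $\int z\,\Phi'(\lambda)d\mu=0$, then*
$$\int|z|^2\Phi''(\lambda)\,d\mu\le Q(f)\int\Phi'(\lambda)\,d\mu .$$
*In particular, every centred extremal satisfies $\beta\int|z|^2d\rho_f\le Q(f)$.*

*Proof.* For $\zeta\in\mathbb C$ put $f_\zeta=fe^{2\alpha\zeta z_j/p}$ and $N_j(\zeta)=\alpha^{-1}\log\|f_\zeta\|_X^p$.

In the Bergman and Hardy cases,
$$\|f_\zeta\|^p=\int e^{2\alpha\operatorname{Re}(\zeta z_j)}d\nu$$
for a probability measure $\nu$. For $A^p_\alpha$ take $d\nu=|f|^pdv_\alpha$. For $H^p$ take a weak-$*$ limit of $|f(t\,\cdot)|^pd\sigma$ as $t\to1$. This measure lives on $S$, where $\alpha|z|^2=n$. In the Hilbert case, $f_\zeta=e^{\alpha\zeta M_j}f$.

In all three cases $N_j$ is smooth, and
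$$\sum_j\partial_\zeta\bar\partial_\zeta N_j(0)=Q(f)-\alpha\sum_j|\partial_\zeta N_j(0)|^2 .$$

The function
$$J_\varepsilon(f_\zeta/\|f_\zeta\|)=\int\Phi\big(\lambda+2\operatorname{Re}(\zeta z_j)-N_j(\zeta)\big)d\mu$$
is maximal at $\zeta=0$. The perturbation of $\lambda$ is bounded on $D$, so we may differentiate twice under the integral. (For $\varepsilon>0$ the integrands have a common compact support, because $\lambda\le-\varepsilon\phi$.)

The first derivative gives $\partial_\zeta N_j(0)=0$. The Laplacian in $\zeta$ then gives
$$\int|z_j|^2\Phi''(\lambda)d\mu\le\partial_\zeta\bar\partial_\zeta N_j(0)\int\Phi'(\lambda)d\mu .$$
Sum over $j$. ∎

## 3. Proofs of Theorems A and B

### Proof of Theorem B

**Step 1: reduction.** Every admissible $\Phi$ is an integral of the functions $(t-\tau)_+$, $\tau<0$, against a positive measure. So it suffices to treat these functions.

Define $\Theta\in C^2(\mathbb R)$ by $\Theta=0$ on $(-\infty,0]$ and $\Theta''(s)=se^{-s}$ for $s>0$. As $\delta\downarrow0$, the functions $\delta\Theta((t-\tau)/\delta)$ converge to $(t-\tau)_+$ from below. By Fatou's lemma we may take $\Phi$ to be one of them. Then $\Phi=0$ on $(-\infty,\tau]$, $\Phi''>0$ on $(\tau,\infty)$, and
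$$\Phi+\Phi'\le C\Phi''\quad\text{on }(-\infty,0]. \tag{4}$$
From now on, constants depend only on $D$ and $\Phi$.

**Step 2: a perturbed maximizer.** Let $0<\varepsilon<1$. For $f$ in the unit ball of $X$, the integrand of $J_\varepsilon(f)$ is supported in the compact set $\{\phi\le|\tau|/\varepsilon\}$. So $J_\varepsilon$ is continuous for locally uniform convergence, and it has a maximizer $f_\varepsilon$ in that ball.

The maximum is at least $J_\varepsilon(1)>0$. Since $\Phi$ is strictly increasing where it is positive, $\|f_\varepsilon\|=1$. Put
$$\lambda=\log u_{f_\varepsilon}-\varepsilon\phi\le0,\qquad I=\int\Phi'(\lambda)d\mu,\qquad W=\int\Phi''(\lambda)d\mu .$$
Both $I$ and $W$ are finite and positive.

By invariance of $\mu$,
$$J_\varepsilon(T_wf_\varepsilon)=\int\Phi(\log u_{f_\varepsilon}-\varepsilon\,\phi\circ\iota_w)d\mu .$$
This is maximal at $w=0$. By (3), and because $\varepsilon>0$, we get $\int z\,\Phi'(\lambda)d\mu=0$. Lemma 4, the bound $Q\le n$ and (2) now give
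$$\int\Phi''(\lambda)|\nabla\phi|^2d\mu\le nI. \tag{5}$$

**Step 3: the maximizer is almost constant.** The function $\Phi'(\lambda)$ is $C^1$, with compact support disjoint from the zeros of $f_\varepsilon$. Off those zeros, $\Delta\lambda=-n(1+\varepsilon)$. Green's formula gives
$$\int\Phi''(\lambda)|\nabla\lambda|^2d\mu=n(1+\varepsilon)I,\qquad\int\Phi''(\lambda)\langle\nabla\lambda,\nabla\phi\rangle d\mu=-nI .$$
Put $\psi_\varepsilon=\lambda+\phi=(p/\alpha)\log|f_\varepsilon|-\varepsilon\phi$. Expanding the square and using (5) and (4), we obtain
$$\int\Phi''(\lambda)|\nabla\psi_\varepsilon|^2d\mu\le n(1+\varepsilon)I-2nI+nI=n\varepsilon I\le C\varepsilon W. \tag{6}$$

**Step 4: no mass escapes to the boundary.** Choose $c_0>0$ with $|z|^2\ge c_0$ on $\{\phi\ge1\}$. Put $\Psi(t)=e^{2nt/c_0}\Phi'(t)$. On $(-\infty,0]$ we have
$$n\Psi\le\tfrac12c_0\Psi',\qquad C^{-1}\Phi''\le\Psi'\le C\Phi''.$$
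Apply Green's formula to $\Psi(\lambda)\chi_L$ and $\phi$, and substitute $\nabla\lambda=\nabla\psi_\varepsilon-\nabla\phi$. With all integrals taken against $\mu$, this gives
$$\int\Psi'(\lambda)\chi_L|z|^2=n\int\Psi(\lambda)\chi_L+\frac1L\int\Psi(\lambda)\chi'(\phi/L)|z|^2+\int\Psi'(\lambda)\chi_L\langle\nabla\psi_\varepsilon,\nabla\phi\rangle .$$

The first term on the right is at most half the left side. The second is at most $CW/L$. The third is at most $C\sqrt\varepsilon\,W$, by Cauchy–Schwarz, (2) and (6). Hence
$$\int_{\{\phi\ge2L\}}\Phi''(\lambda)d\mu\le C(L^{-1}+\sqrt\varepsilon)\,W .$$

For one large fixed $L$ and all small $\varepsilon$, the right side is at most $W/2$. Then
$$W\le2\mu(\{\phi<2L\})\sup\Phi'',$$
so $W$ stays bounded as $\varepsilon\to0$. With (4), for every $L\ge1$ and all small $\varepsilon$ we obtain
$$\int_{\{\phi\ge2L\}}\Phi(\lambda)d\mu\le C(L^{-1}+\sqrt\varepsilon). \tag{7}$$

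**Step 5: the limit.** Along some sequence $\varepsilon\to0$, the functions $f_\varepsilon$ converge locally uniformly to some $f_0$ with $\|f_0\|\le1$. On compact sets, $\Phi(\lambda)\to\Phi(\log u_{f_0})$ uniformly. By (7), $\limsup J_\varepsilon(f_\varepsilon)\le J_0(f_0)$.

For any $f$ in the unit ball, monotone convergence then gives
$$J_0(f)=\lim J_\varepsilon(f)\le\limsup J_\varepsilon(f_\varepsilon)\le J_0(f_0).$$

Taking $f=1$ shows that the open set $\{\log u_{f_0}>\tau\}$ is nonempty. By (6), the bound on $W$ and Fatou's lemma, $\nabla\log|f_0|=0$ on this set. So $f_0$ is a constant of modulus at most one. Therefore $J_0(f)\le J_0(f_0)\le J_0(1)$, as claimed. ∎

### Proof of Theorem A

Theorem B with $\Phi(t)=e^{\beta t}$ gives (1). In particular, the function $1$ is an extremal.

If $f$ is a centred extremal, Lemma 4 gives $\beta\int|z|^2d\rho_f\le n$. Lemma 3 then forces $\nabla\log|f|=0$ off the zeros of $f$, so $f$ is constant. Apply (∗). ∎

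## 4. Proof of Theorem C

**Lemma 5.** *For $X=A^p_\alpha$ and $\gamma-1<\alpha<\beta$, an extremal exists.*

*Proof.* If $\|f\|_X=1$, then
$$\|f\|^q_{A^q_\beta}\le(c_\beta/c_\alpha)\sup u_f^{\beta-\alpha}\le c_\beta/c_\alpha.$$
So the supremum $\Lambda$ of the left side is finite. The same estimate shows that $\sup u_{f_k}$ is bounded below along a maximizing sequence $f_k$. After applying suitable operators $T_w$ and passing to a subsequence, $f_k\to f\ne0$ locally uniformly.

The Brezis–Lieb lemma [BL] says that $\|f_k\|^t-\|f_k-f\|^t\to\|f\|^t$ for a bounded, almost everywhere convergent sequence in $L^t$, $0<t<\infty$. Put $c=\|f\|_X^p\in(0,1]$ and apply the lemma in both spaces:
$$\Lambda\le\|f\|^q_{A^q_\beta}+\Lambda(1-c)^{\beta/\alpha}\le\Lambda\big(c^{\beta/\alpha}+(1-c)^{\beta/\alpha}\big).$$
Hence $c=1$, and $f$ is an extremal. ∎

For a $C^1$ map $Y:D\to\mathbb C^n$, let $\partial Y$ be the complex-linear part of its derivative. Write $\|\cdot\|_1$ for the trace norm.

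**Lemma 6.** *Let $\beta>\gamma-1$, and let $Y$ be a $C^1$ map with $|Y|\in L^1(v_\beta)$. Then*
$$(\beta-\gamma+1)\operatorname{Re}\int\langle Y,z\rangle dv_\beta\le\int\|\partial Y\,B^{1/2}\|_1\,dv_\beta .$$

*Proof.* Replacing $Y$ by $\int_Kk^{-1}Y(kz)\,dk$ preserves the left side and does not increase the right side. So assume that $Y$ is $K$-equivariant.

Write $\mathsf D(u,v)z=\{u,v,z\}$ for the Jordan triple product, normalized by $\{e_j,e_j,e_j\}=2e_j$. The common fixed space of the Peirce reflections $e^{i\pi\mathsf D(e_j,e_j)}\in K$ is $\bigoplus\mathbb Ce_j$. Hence
$$Y\Big(\sum t_je_j\Big)=\sum Y_j(t)e_j.$$

We compute $P=\partial Y$ at $z=\sum t_je_j$, with the $t_j$ positive and distinct. Let $P'$ be the antilinear part of $dY$. Equivariance gives $dY(Rz)=RY(z)$ for every $R$ in the Lie algebra of $K$.

* Take $R=i\mathsf D(e_j,e_j)$. This gives
$$\langle Pe_j,e_j\rangle=\tfrac12(\partial_{t_j}Y_j+Y_j/t_j)=\partial_{x_j}(t_jY_j).$$
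* Let $v\in Z_{ij}$, with $i,j\ge1$ distinct, and take $R=\mathsf D(v,e_i)-\mathsf D(e_i,v)$. Then $R\sum c_ke_k=c_iv-c_jv^*$, where $v^*=\{e_i,v,e_j\}$ is antilinear in $v$. Comparing the parts that are linear in $v$ gives $t_iPv-t_jP'v^*=Y_iv$. The same holds with $i$ and $j$ exchanged. Eliminating $P'v^*$ gives
$$(x_i-x_j)Pv=(t_iY_i-t_jY_j)v.$$
* For $v\in Z_{0i}$, the same $R$ gives $t_iPv=Y_iv$.

Put $\eta_j=t_j\operatorname{Re}Y_j$, so that $\operatorname{Re}\langle Y,z\rangle=\sum\eta_j$. The trace norm dominates the sum of the moduli of the diagonal entries in any orthonormal basis. Therefore
$$\|PB^{1/2}\|_1\ge\sum_jy_j|\partial_{x_j}\eta_j|+b\sum_j\sqrt{y_j}\,\frac{|\eta_j|}{x_j}+a\sum_{i<j}\sqrt{y_iy_j}\,\frac{|\eta_i-\eta_j|}{|x_i-x_j|}. \tag{8}$$

On $K$-invariant functions, $v_\beta$ is a constant multiple of $\Omega\,dx$ on $(0,1)^r$, where
$$\Omega=\prod_jy_j^{\beta-\gamma}x_j^b\prod_{i<j}|x_i-x_j|^a.$$
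Almost everywhere,
$$\frac1\Omega\sum_j\partial_{x_j}\big(y_j|\eta_j|\Omega\big)=-(\beta-\gamma+1)\sum_j|\eta_j|+\sum_jy_j\partial_{x_j}|\eta_j|+b\sum_j\frac{y_j|\eta_j|}{x_j}+a\sum_{i<j}\frac{y_i|\eta_i|-y_j|\eta_j|}{x_i-x_j}.$$
If $x_i>x_j$, then $y_i\le\sqrt{y_iy_j}\le y_j$, and so
$$y_i|\eta_i|-y_j|\eta_j|\le\sqrt{y_iy_j}\,|\eta_i-\eta_j|.$$
By (8), the last three terms of the identity add up to at most $\|PB^{1/2}\|_1$.

Multiply the identity by $\kappa_L\Omega$ and integrate by parts. There are no boundary terms, because $\eta_j=0$ at $x_j=0$ and $\kappa_L=0$ near $x_j=1$. Since $|y_j\partial_{x_j}\kappa_L|\le2/L$, we get
$$(\beta-\gamma+1)\int\kappa_L\sum|\eta_j|\,\Omega\,dx\le\int\|PB^{1/2}\|_1\Omega\,dx+\frac2L\int\sum|\eta_j|\,\Omega\,dx .$$
Let $L\to\infty$. ∎

### Proof of the theorem

By Lemma 5 and (∗), it suffices to rule out a nonconstant centred extremal $f$. Write $\rho=\rho_f$ and $s=\beta/\alpha=q/2>1$. Norms and inner products of functions are those of $A^2_\alpha$.

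For $g\in A^2_\alpha$ and real $t$, extremality gives
$$\int|1+tg/f|^{2s}d\rho\le\|f+tg\|^{2s},$$
with equality at $t=0$. Both sides are $C^2$ near $t=0$, because $q>2$. The first-order terms for $g$ and $ig$ give
$$\int\frac gf\,d\rho=\langle g,f\rangle. \tag{9}$$
For $g\perp f$, the second-order terms give
$$s\int\Big|\frac gf\Big|^2d\rho+(s-1)\operatorname{Re}\int\Big(\frac gf\Big)^2d\rho\le\|g\|^2. \tag{10}$$

Put
$$g_j=M_j^*f,\qquad \omega=(g_1/f,\dots,g_n/f),\qquad A=\sum\|g_j\|^2.$$
By (9) and centring, $z_jf\perp f$, and hence also $g_j\perp f$. Applying (9) to $z_jg_j$ gives
$$\sum_j\int z_j\omega_j\,d\rho=A .$$

Apply (10) to $z_jf+g_j$ and to $i(z_jf-g_j)$. Average the two inequalities, sum over $j$, and multiply by $\alpha$. By Lemma 1(b),
$$\beta\int(|z|^2+|\omega|^2)d\rho+2(\beta-\alpha)A\le\alpha\sum\|M_jf\|^2+\alpha A<n+2\alpha A. \tag{11}$$

Now apply Lemma 6 to
$$Y=|f|^{q-2}f\,(\bar g_1,\dots,\bar g_n)=|f|^q\bar\omega .$$
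This map is $C^1$ because $q>2$, and it is integrable by Hölder's inequality. Off the zeros of $f$ we have $\partial Y=\bar\omega\otimes\partial|f|^q$, which has rank at most one. With $\psi=(q/\beta)\log|f|$, it follows that
$$\|\partial Y\,B^{1/2}\|_1=\beta|f|^q|\nabla\psi||\omega| .$$
Lemmas 6 and 3 give
$$2(\beta-\gamma+1)A\le2\beta\int|\nabla\psi||\omega|\,d\rho\le\beta\int(|\nabla\psi|^2+|\omega|^2)d\rho\le\beta\int(|z|^2+|\omega|^2)d\rho-n .$$
Together with (11), this yields $(2\beta-2\alpha-\gamma+1)A<0$. That is impossible when $\beta\ge\alpha+(\gamma-1)/2$. ∎

## 5. The remaining Bergman parameters in rank one

**Proposition 7** (cf. [Ku], [Ka]). *On $\mathbb B_n$, inequality (1) holds with kernel extremals for $X=A^p_\alpha$, for all $p>0$ and $n<\alpha<\beta$.*

*Proof.* By Lemma 5 and (∗), it suffices to rule out a nonconstant centred extremal $f$. Put $U=|f|^{p/\alpha}$. For $\nu\in\{\alpha,\beta\}$ and $t\ge0$ define
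$$R_\nu=\frac{\int U^\nu dv_{\nu+1}}{\int U^\nu dv_\nu},\qquad e^{-\nu\ell_\nu(t)}=\frac{\int U(e^{-t/2}z)^\nu dv_\nu}{\int U^\nu dv_\nu}.$$
Since $dv_{\nu+1}=\frac\nu{\nu-n}(1-|z|^2)dv_\nu$, Lemma 4 says that
$$(\beta-n)(1-R_\beta)\le(\alpha-n)(1-R_\alpha). \tag{12}$$

The radial moments are $\int|z|^{2k}dv_\nu=(n)_k/(\nu)_k$. They show that $v_{\nu+1}$ is the average of the images of $v_\nu$ under $z\mapsto e^{-t/2}z$, with weight $\nu e^{-\nu t}dt$. Thus
$$R_\nu=\int_0^\infty\nu e^{-\nu(t+\ell_\nu(t))}dt .$$

Comparing $f$ with its dilates gives $\ell_\beta\ge\ell_\alpha$. By Hardy's convexity theorem on complex lines and Hölder's inequality, $\ell_\alpha$ is concave. It is continuous with $\ell_\alpha(0)=0$, and it is strictly increasing because $f$ is not constant. In particular, $R_\alpha<1$.

Let $t(y)$ be the inverse of $t\mapsto t+\ell_\alpha(t)$. It is convex, so
$$R_\beta\le\int_0^\infty e^{-y}\,t'(y/\beta)\,dy\le\int_0^\infty e^{-y}\,t'(y/\alpha)\,dy=R_\alpha<1 .$$
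This contradicts (12). ∎

## References

[AZ] J. Arazy and G. Zhang, *Homogeneous multiplication operators on bounded symmetric domains*, J. Funct. Anal. 202 (2003).

[BKSZ] O. F. Brevig, A. Kulikov, K. Seip and I. Zlotnikov, *Contractive Hardy–Littlewood inequalities in the Dirichlet range*, arXiv:2510.14333.

[BL] H. Brezis and E. Lieb, *A relation between pointwise convergence of functions and convergence of functionals*, Proc. Amer. Math. Soc. 88 (1983).

[BST] D. Békollé, B. F. Sehba and E. L. Tchoundja, *The Duren–Carleson theorem in tube domains over symmetric cones*, arXiv:1601.04899.

[DGW] H. Dan, K. Guo and Y. Wang, *A sharp inequality of Hardy–Littlewood type via derivatives*, arXiv:1908.01320.

[FK] J. Faraut and A. Korányi, *Function spaces and reproducing kernels on bounded symmetric domains*, J. Funct. Anal. 88 (1990).

[FL] R. L. Frank and E. H. Lieb, *Sharp constants in several inequalities on the Heisenberg group*, Ann. of Math. 176 (2012).

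[GKP] S. Ghara, S. Kumar and P. Pramanick, *$\mathbb K$-homogeneous tuple of operators on bounded symmetric domains*, arXiv:2002.01298.

[HY] F. Hang and P. Yang, *A perturbation approach for Paneitz energy on standard three sphere*, Int. Math. Res. Not. (2020).

[HZ] R. van Haastrecht and G. Zhang, *Wehrl inequalities for matrix coefficients of holomorphic discrete series*, arXiv:2412.18382.

[Ka] D. Kalaj, *The Gromov–Ros conjecture for rank-one symmetric spaces of noncompact type*, arXiv:2607.20055.

[Ko] A. Korányi, *The Poisson integral for generalized half-planes and bounded symmetric domains*, Ann. of Math. 82 (1965).

[Ku] A. Kulikov, *Functionals with extrema at reproducing kernels*, Geom. Funct. Anal. 32 (2022).

[Ll] A. Llinares, *Contractive inequalities between Dirichlet and Hardy spaces*, Rev. Mat. Iberoam. 40 (2024).

[Lo] O. Loos, *Bounded Symmetric Domains and Jordan Pairs*, University of California, Irvine, 1977.

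[Up] H. Upmeier, *Eigenvalues of $K$-invariant Toeplitz operators on bounded symmetric domains*, Integral Equations Operator Theory 93 (2021).
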